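\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\A{{\mathbb A}}\def\P{{\mathbb P}}\def\O{{\mathcal O}}
\def\p{{\mathfrak p}}\def\q{{\mathfrak q}}\def\fa{{\mathfrak a}}
\def\fc{{\mathfrak c}}\def\fd{{\mathfrak d}}\def\fm{{\mathfrak m}}\def\fs{{\mathfrak s}}
\def\N{{\rm N}}\def\GL{{\rm GL}}\def\SL{{\rm SL}}\def\PGL{{\rm PGL}}
\def\rad{\mathop{\rm rad}}\def\eps{\epsilon}
\def\BB{{\mathcal B}}\def\PP{{\mathcal P}}\def\LL{{\mathcal L}}\def\VV{{\mathcal V}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent{\bf Proof:}}{$\Box$\vspace{2ex}}

\title{Lower order terms, with a power-saving error, in the average size of the
$3$-Selmer groups of elliptic curves over any number field}
\author{Claude}
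\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Write an elliptic curve over $\Q$ as $E_{A,B}:y^2=x^3+Ax+B$, with integers $A,B$
for which no prime satisfies both $p^4\mid A$ and $p^6\mid B$, and give it the
height $H(E_{A,B})=\max\{4|A|^3,27B^2\}$. Bhargava and Shankar~\cite{BS} proved
that the $3$-Selmer group $S_3(E)$ has average size $4$ in this ordering, that is,
\[
\sum_{H(E)<X}(\#S_3(E)-4)=o(X^{5/6}).
\]
Bhargava, Shankar, and Wang~\cite{BSW} have since shown that the average is $4$
over every number field.

In this article we expand this sum, over any number field, through the term of
order $X^{3/4}$, with an error that is smaller by a power of $X$. For a place $v$
of a number field $K$ and an elliptic curve $E_{A,B}$ over $K_v$, put
\[
\Omega_v(A,B):=\int_{E_{A,B}(K_v)}\Bigl|\frac{dx}{2y}\Bigr|_v .
\]
Throughout, $K_v$ carries the measure that gives $\O_v$ volume $1$ if $v$ is
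finite, Lebesgue measure if $v$ is real, and twice Lebesgue measure if $v$ is
complex. Over $\Q$ our result reads as follows.

\begin{theorem}\label{thQ}
There is a constant $c_2$ such that
\[
\sum_{H(E)<X}(\#S_3(E)-4)=c_1X^{3/4}\log X+c_2X^{3/4}+O(X^{3/4-1/48000}),
\]
where
\[
c_1=\frac1{\pi^2\zeta(9)}\iint_{4|A|^3<1,\ 27B^2<1}\Omega_\infty(A,B)\,dA\,dB>0 .
\]
\end{theorem}

Now let $K$ be a number field of degree $n$, with ring of integers $\O$ and
discriminant $D_K$. For $E=E_{A,B}$ over $K$, let $\fa$ be the smallest
fractional ideal with $A\in\fa^4$ and $B\in\fa^6$. We use the naive height with
a smooth metric at infinity:
\[
H_K(E):=\N\fa^{-12}\prod_{\iota:K\to\C}\bigl(|\iota A|^6+|\iota B|^4\bigr)^{1/2}.
\]

\begin{theorem}\label{thK}
Let $K$ be any number field, and let $\omega\in C_c^\infty(\R_{>0})$ be
nonnegative and nonzero. There are constants $c_1>0$ and $c_2$, depending on $K$
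and $\omega$, such that
\[
\sum_{E/K}\frac{2\,(\#S_3(E)-4)}{\#{\rm Aut}_K(E)}\,\omega\Bigl(\frac{H_K(E)}X\Bigr)
=c_1X^{3/4}\log X+c_2X^{3/4}+O\bigl(X^{3/4-1/(48000n^2)}\bigr).
\]
\end{theorem}

Both statements follow from a theorem that allows local conditions. A pair
$(A,B)\in\O_\p^2$ is {\it minimal} if it is not in $\p^4\times\p^6$. For each
prime $\p$ let $\Phi_\p$ be the indicator function of a compact open set
$\Sigma_\p\subset\O_\p^2\setminus\{0\}$. For all but finitely many $\p$, we
require $\Sigma_\p$ to be either the set of minimal pairs or the complement of
$\p\times\p$; the second choice imposes semistability. Let $\Phi_\infty$ be a
real smooth function of compact support on $K_\infty^2$, where
$K_\infty=K\otimes\R$. If $K=\Q$, we also allow $\Phi_\infty$ to be the
indicator function of a product of two bounded intervals, and we call this the
{\it sharp case}. Put $\Phi=\Phi_\infty\prod_\p\Phi_\p$ and
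$\Omega_\infty=\prod_{v\mid\infty}\Omega_v$. For $Y\ge2$, let $\lambda$ be the
idele equal to $Y^{1/n}$ at the infinite places and to $1$ elsewhere.

\begin{theorem}\label{thgen}
There is a constant $\beta=\beta(K,\Phi)$ such that
\[
\sum_{\substack{(A,B)\in\O^2\\4A^3+27B^2\ne0}}
\Phi(\lambda^{-4}A,\lambda^{-6}B)\,(\#S_3(E_{A,B})-4)
=Y^9(2\alpha\log Y+\beta)+O\bigl(Y^{9-1/(4000n^2)}\bigr),
\]
where
\[
\alpha=\frac{{\rm Res}_{s=1}\zeta_K(s)}{|D_K|^{3/2}}
\int_{K_\infty^2}\Phi_\infty\Omega_\infty\ \prod_\p
\Bigl[\Bigl(1-\frac1{\N\p}\Bigr)\int_{\Sigma_\p}\Omega_\p\Bigr].
\]
\end{theorem}

The main term $4$ is the same in all these families, but the next term is not.
For example, among the curves with a prescribed good reduction at a prime
$\p\nmid6$, the excess of the average over $4$ is asymptotically proportional to
the number of points on the reduced curve. We obtain $\beta$ from convergent
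integrals and series, which we do not evaluate in closed form. The exponent in
the error has not been optimized, and we do not treat sharp cutoffs when $n>1$.

The closest earlier work is that of Shankar and Taniguchi~\cite{ST}, who found a
secondary term $cX^{3/4}$, with a power-saving error, for $2$-Selmer groups over
$\Q$. We take from it the plan of expanding the Selmer weights into periodic
functions, treating small moduli by Poisson summation and large moduli by a
uniformity estimate. Like them, we use the slicing method of Bhargava, Shankar,
and Tsimerman~\cite{BST} in the cusp. The parametrization by ternary cubic forms
and the averaging method are those of~\cite{BS}.

The forms to be counted have ten coefficients of norm about $Y=X^{1/12}$, so we
need an error below $Y^9$. The error term in the geometric sieve of
Ekedahl~\cite{Ek} and Bhargava~\cite{Bh} is exactly $Y^9$ in this situation. Our
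proof has three main steps.
\begin{itemize}
\item In~\cite{BS} a form is weighted by the reciprocal of its number of integral
models. (These models were counted by Sadek~\cite{Sa}.) We show instead that the
models span a subcomplex of the Bruhat--Tits building with Euler characteristic
$1$, and we give each model its share of that Euler characteristic. At almost
all $\p$ the resulting weight is defined modulo $\p^6$ and equals $1$ outside a
subvariety of codimension two. The construction is modelled on the
Euler--Poincar\'e functions of Kottwitz~\cite{Ko}.
\item We improve the geometric sieve by a power of $Y$. The locus to be sieved is
a cone, so we may count rational points of small denominator on each line, and
fewer lines are then needed. Homogeneity is used in a related way in the work of
Greaves~\cite{Gr} on binary forms.
\item We evaluate the contribution of the cusp. The logarithm comes from cubics
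having a rational point of small height that is not a flex.
\end{itemize}

In Section 2 we count ternary cubic forms with a general class of weights. In
Section 3 we construct the weights that count Selmer elements, compute the local
masses, and deduce Theorems~\ref{thQ}--\ref{thgen}.

\section{The weighted number of ternary cubic forms having bounded invariants}

Let $V$ be the space of ternary cubic forms $f=\sum a_{ijk}x^iy^jz^k$. The group
$G=\PGL_3$ acts on $V$ by $(g\cdot f)(x,y,z)=\det(g)^{-1}f((x,y,z)g)$. We
normalize the invariants $A(f)$ and $B(f)$, of degrees $4$ and $6$, so that
\[
F_{A,B}:=x^2z-y^3-Ayz^2-Bz^3
\]
has invariants $A$ and $B$. The discriminant $\Delta=-16(4A^3+27B^2)$ lies in
$\Z[a_{ijk}]$. A form over $K$ is {\it strongly irreducible} if $\Delta\neq0$
and it has no $K$-rational flex.

Let $Z\subset V$ be the union of the locus of geometrically reducible forms
(including $0$) and the locus $A=B=0$. It is a closed cone of codimension two,
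contained in $\{\Delta=0\}$. We fix finitely many integral equations for it.

Let $\A$ be the adeles of $K$, with idele norm $|\cdot|_\A$. Let $\mathbf K$ be
the standard maximal compact subgroup of $G(\A)$. Normalize $dg=\prod dg_v$ so
that $G(K)\backslash G(\A)$ and all the $G(\O_\p)$ have volume $1$. Integrals over
the adelic points of an affine space use the measure for which $\A^m/K^m$ has
volume $1$.

We recall from \cite[\S\S2.1, 3.1, 3.2]{BS} that the map
$(h,A,B)\mapsto h\cdot F_{A,B}$ has constant Jacobian $\mathcal J\in\Q^\times$
with respect to an invariant form on $G$. Moreover, a nonsingular form over $\R$
(resp.\ $\C$) is equivalent to $F_{A,B}$ and has a stabilizer of order $3$
(resp.\ $9$). Fix a left $\mathbf K_\infty$-invariant $\theta\geq0$ in
$C_c^\infty(G(K_\infty))$ with integral $3^{-n}$, and set
\[
\phi_\infty(f):=\sum_{h\cdot F_{A,B}=f}\theta(h)\Phi_\infty(A,B).
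\]
This is a pushforward under a local diffeomorphism. Hence $\phi_\infty$ is smooth
with compact support, except in the sharp case, where it is such a function
multiplied by $\Phi_\infty(A(f),B(f))$. It is $\mathbf K_\infty$-invariant, and
for nonsingular $f$,
\begin{equation}\label{orbinf}
\int_{G(K_\infty)}\phi_\infty(g^{-1}f)\,dg=\Phi_\infty(A(f),B(f)).
\end{equation}

For each $\p$, let $w_\p$ be a real, locally constant, $G(\O_\p)$-invariant
function on $V(K_\p)$, supported on integral forms with invariants in
$\Sigma_\p$. Write $\pi$ for a uniformizer and $\bar f$ for the reduction of $f$.
We call $(w_\p)$ {\it admissible} if there is a constant $C$ such that the
following hold on $V(\O_\p)$ for almost all $\p$.
\begin{itemize}
\item[(W1)] We have $|w_\p|\le C$, and $w_\p(f)=1$ if $\bar f\notin Z$. Also
$w_\p(cf)=w_\p(f)$ for $c\in\O_\p^\times$.
\item[(W2)] The value $w_\p(f)$ depends only on $f$ modulo $\p^6$.
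\item[(W3)] For each coset $D=f_1+\p^jV(\O_\p)$, there is a nonzero polynomial
$P_D$ over $\O/\p$, of degree at most $C$, such that $w_\p$ is constant on
$\{f_1+\pi^jf:P_D(\bar f)\ne0\}$.
\end{itemize}
Put $\phi=\phi_\infty\prod_\p w_\p$ and $\phi_g(f)=\phi(\lambda^{-1}g^{-1}f)$, and
define
\[
N(\phi;Y):=\sum_f\frac1{\#{\rm Stab}_{G(K)}(f)}\int_{G(\A)}\phi_g(f)\,dg,
\]
where $f$ runs over the $G(K)$-orbits of strongly irreducible forms. Each
integrand has compact support, since the orbit map of a nonsingular form is
proper and a form with good reduction at $\p$ has only one integral model there.

For $e\in\P^2(K)$ put $h(e,g)=Y|\det g|_\A^{-1}\prod_v\|eg\|_v^3$. Here
$\|\cdot\|_v$ is the maximum norm, the Euclidean norm, or the square of the
Euclidean norm, according as $v$ is finite, real, or complex. By the mean value
theorem of Siegel and Weil~\cite{We}, the mean number of $e$ with $h(e,g)\le x$
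is the volume of $\{e\in\A^3:0<\prod\|e\|_v^3\le x/Y\}/K^\times$. In polar
coordinates this gives
\begin{equation}\label{siegel}
\int_{G(K)\backslash G(\A)}\!\!\#\{e:h(e,g)\le x\}\,dg=\frac{\sigma x}Y,\qquad
\sigma=\frac{{\rm Res}_{s=1}\zeta_K(s)}{3|D_K|}\prod_{v\mid\infty}\mu_v
\prod_\p\Bigl(1-\frac1{\N\p}\Bigr)\mu_\p ,
\end{equation}
where $\mu_v$ is the volume of $\P^2(K_v)$ for the measure
$\|(x,y,1)\|_v^{-3}dx\,dy$. Finally, for $a\in\A$, let $\phi_1(a)$ be the
integral of $\phi$ over $\{f\in V(\A):a_{300}=a\}$. This section is devoted to
the following theorem.

\begin{theorem}\label{thcount}
Let $(w_\p)$ be admissible and put $c_0=\int_{V(\A)}\phi$. For some constant
$\beta$,
\[
N(\phi;Y)=c_0Y^{10}+Y^9\bigl(2\sigma\phi_1(0)\log Y+\beta\bigr)
+O\bigl(Y^{9-1/(4000n^2)}\bigr).
\]
\end{theorem}

We take $Y$ large. Implied constants may depend on $K$, $\phi$, and the
arbitrarily small $\eps>0$. We set
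\[
\kappa=\frac1{70n},\qquad T_1=Y^{1/(50n)},\qquad T_0=Y^{-\tau}\quad
\mbox{with }\tau\in\Bigl\{\frac1{10},\frac1{20}\Bigr\}.
\]

\subsection{Reduction theory and averaging}

Let $\BB\subset\PP$ be the lower triangular subgroup and the stabilizer of
$e_1=[1:0:0]$. Write $g=utk$, with $u\in\BB(\A)$ unipotent,
$t={\rm diag}(t_1,t_2,t_3)$, and $k\in\mathbf K$. Put
\[
s_1=|t_2/t_1|_\A,\qquad s_2=|t_3/t_2|_\A,\qquad a(g)=\frac{\lambda t_1^2}{t_2t_3},
\qquad T=|a(g)|_\A=h(e_1,g)=\frac Y{s_1^2s_2}.
\]
Then $dg$ is a constant multiple of $(s_1s_2)^{-2}du\,d^\times t\,dk$.

Call $g$ {\it reduced} if $u$ lies in a fixed compact set, and $t$ is a positive
real diagonal matrix times an element of a fixed compact set. These sets can be
chosen so that the following holds~\cite{Bo}. Every $g$ can be made reduced by
$\BB(K)$; using $\PP(K)$ we can also arrange $s_2\gg1$; and using $G(K)$ we can
arrange $s_1,s_2\gg1$. In the last case
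\begin{equation}\label{minima}
h(g):=\min_eh(e,g)\asymp T,\qquad h(e,g)\gg Ys_1/s_2\quad\mbox{for }e\ne e_1.
\end{equation}

The finite parts of the reduced elements lie in a compact set. We may therefore
fix a finite set of {\it bad} primes, outside of which (W1)--(W3) hold and all
reduced $g$ lie in $G(\O_\p)$. We include in it all primes of small residue
characteristic, and call the other primes {\it good}. There is a fixed lattice
$V_0=N_0^{-1}V(\O)$, with $N_0\in\Z$ divisible only by bad primes, such that for
reduced $g$,
\[
\phi_g(f)=\phi_\infty(\lambda^{-1}g_\infty^{-1}f)\,w_0(f)\prod_{\p\ {\rm good}}w_\p(f).
\]
Here $w_0$ is one of finitely many periodic functions supported on $V_0$.

Let $|\cdot|$ denote a fixed Euclidean norm on $K_\infty$ or $V(K_\infty)$, and
put $\|f\|=|\lambda^{-1}g_\infty^{-1}f|$. Thus $\phi_g$ is supported on
$\|f\|\ll1$. Attach to the ten coefficients the following {\it widths}:
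\[
\begin{array}{cccccccccc}
a_{300}&a_{210}&a_{201}&a_{120}&a_{030}&a_{111}&a_{021}&a_{102}&a_{012}&a_{003}\\[2pt]
\frac Y{s_1^2s_2}&\frac Y{s_1s_2}&\frac Y{s_1}&\frac Y{s_2}&\frac{Ys_1}{s_2}&Y&Ys_1&Ys_2&Ys_1s_2&Ys_1s_2^2
\end{array}
\]
Their product is $Y^{10}$. If $s_1,s_2\gg1$, then all widths are $\gg T$, and the
ball $\|f\|\le1$ is comparable to the box $|a_{ijk}|\le({\rm width})^{1/n}$. In
\S\S\ref{ssieve}--\ref{smain}, the element $g$ is reduced and
$|\log s_i|\ll\log Y$.

Let $\Theta(g)$ be the sum of $\phi_g(f)$ over those $f\in V(K)$ with
$\Delta(f)\neq0$ that have no flex $e\in\P^2(K)$ with $h(e,g)<T_0$. When
$\int\Theta$ is unfolded, the strongly irreducible forms contribute $N(\phi;Y)$.
The remaining forms are covered by the next lemma, which is proved in
\S\ref{sflex}.

\begin{lemma}\label{lflex}
We have $\int_{G(K)\backslash G(\A)}\Theta(g)\,dg=N(\phi;Y)+O(Y^{8.55+\eps})$.
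\end{lemma}

\subsection{Uniformity estimates and a geometric sieve for cones}\label{ssieve}

Let $\p$ be good and $0\le j\le6$. Let $w_\p^{[j]}(f)$ be the constant in (W3)
for the coset $f+\p^jV(\O_\p)$. It is the value taken on more than half of that
coset. So $w_\p^{[j]}$ has the same invariance properties as $w_\p$, and we have
$w_\p^{[0]}=1$ and $w_\p^{[6]}=w_\p$.

For $1\le j\le6$, let $U_{\p,j}$ be the union of the cosets modulo $\p^j$ on which
$w_\p$ is not identically equal to $w_\p^{[j-1]}$. It contains the support of
$w_\p^{[j]}-w_\p^{[j-1]}$ and is stable under $\O_\p^\times$. A coset modulo
$\p^j$ that meets $U_{\p,j+1}$ is one on which $w_\p$ is not constant, so
$U_{\p,j+1}\subset U_{\p,j}$. Also $U_{\p,1}$ reduces into $Z$. By (W3), the
density of $U_{\p,j}$ is therefore $O(\N\p^{-j-1})$.

The letter $\q$ will denote a product of good primes with exponents at most $6$.
Put
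\[
w_\q=w_0\prod_{\p^j\|\q}(w_\p^{[j]}-w_\p^{[j-1]}),\qquad
\mu(\q)=\frac1{\N\q\cdot\N\rad\q}.
\]
Then $w_\q\ll\N\q^\eps$, and its support has density $\ll\N\q^\eps\mu(\q)$. For
$f\in V_0\setminus Z$, let $\q(f)=\prod\p^j$, where $j$ is the largest index with
$f\in U_{\p,j}$ (and $j=0$ if there is none). The finite part of $\phi_g(f)$ is
$\sum_{\q\mid\q(f)}w_\q(f)$. Every prime factor of $\q(f)$ divides the values at
$f$ of the equations of $Z$. So for $\|f\|\ll1$ we have $\N\q(f)\le Y^{O(1)}$ and
$\sum_\q|w_\q(f)|\ll Y^\eps$.

By a {\it slice} we mean one of the following affine subspaces $S$ over $K$,
assumed to meet $V_0$: a hyperplane through the origin, $S_a=\{a_{300}=a\}$, or
\[
S_{c,d}=\{a_{300}=a_{210}=0,\ a_{201}=c,\ a_{120}=d\}\qquad(cd\neq0).
\]
The nonsingular forms in the various $S_{c,d}$ are exactly those that pass through
$e_1$ with tangent $z=0$ and have no flex at $e_1$.

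\begin{lemma}\label{lgeom}
No component of $Z$ or of $\{\Delta=0\}$ lies in a hyperplane. On a slice $S$, the
polynomial $\Delta$ is nonzero and $Z\cap S$ has codimension at least two. Modulo
a good prime $\p$, no slice is contained in $Z$. The proportion of the points of
$S$ modulo $\p$ that lie in $Z$ is $O(\N\p^{-2})$ if $S=S_a$, or if $S=S_{c,d}$
and $\p\nmid cd$.
\end{lemma}

\begin{proof}
The components are $G$-stable cones and $V$ is irreducible, which gives the first
claim. This handles hyperplanes through the origin, and scaling handles $S_a$ for
$a\ne0$. The pairs consisting of a cubic and a smooth non-flex point on it form a
variety that is smooth over $V$. So the preimage of $Z$ in it has codimension at
least two, and $\Delta$ does not vanish identically on it. As $G$ is transitive on
flags and the diagonal torus is transitive on the pairs $(c,d)$, the same holds
on $S_{c,d}$.

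By the torus action, the statements modulo $\p$ about $S_a$ and $S_{c,d}$ concern
finitely many fixed subspaces, and so follow from characteristic zero. It remains
to see that $S_{c,d}\not\subset Z$ when $cd=0$. Otherwise the closed cone $Z$ would
contain $S_{0,0}$, and with it the irreducible nodal cubic $xyz+y^3+z^3$.
\end{proof}

We next study $\q(f)$ along lines. Let $S$ be $V$ or a slice, and let
$S^0\subset V_0$ be the lattice of vectors parallel to $S$. Let $b\in S^0$.
\begin{itemize}
\item If $S=V$, put $\q_S(f)=\q(f)$. Say that $b$ is {\it transversal} to $f$ at
$\p$ if the top degree part of $P_D$ is nonzero at $\bar b$ for each of the cosets
$D=f+\p^jV(\O_\p)$, $0\le j\le5$.
\item If $S$ is a slice, put $\q_S(f)=\rad\q(f)$. For each $\p$ fix an equation of
$Z$ whose restriction to $S$ is nonzero modulo $\p$. Say that $b$ is
{\it transversal} at $\p$ if the top degree part of this restriction is nonzero at
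$\bar b$.
\end{itemize}
Let $\q(f,b)$ be the part of $\q_S(f)$ supported on the primes where $b$ is
transversal. If $f$ is not integral at some good prime, we omit that prime from
these definitions. Call $b$ {\it generic} for $f$ if the line $f+\overline Kb$
misses $Z$ and $\N\q(f,b)\ge Y^{-\eps}\N\q_S(f)$.

\begin{lemma}\label{lline}
Let $f\in S(K)\setminus Z$ have height $Y^{O(1)}$.
\begin{itemize}
\item[{\rm(a)}] Suppose that $b_1,\ldots,b_m$ generate a subgroup of finite index
in $S^0$ that surjects onto $S^0/\p S^0$ for all $\p\mid\q(f)$. If $B_i\gg\log Y$
for all $i$, then at least half of the vectors $\sum n_ib_i$, with integers
$1\le n_i\le B_i$, are generic for $f$.
\item[{\rm(b)}] Suppose that $f\in V_0$, that $b\in S^0$ has height $Y^{O(1)}$,
and that $f+\overline Kb$ misses $Z$. Consider the pairs $(\q,\,x\bmod\q)$, where
$x\in K$, $\q=\q(f+xb,b)$, and $x$ is integral at $\q$. There are $O(Y^\eps)$ such
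pairs.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Choose the $n_i$ at random. By Lemma~\ref{lgeom}, the directions of the lines
from $f$ to $Z\cap S$ lie on a hypersurface of bounded degree. So the line meets
$Z$ with probability $O(1/\log Y)$. Failure of transversality at $\p\mid p$ is the
vanishing modulo $\p$ of a nonzero polynomial of bounded degree in the $n_i$. This
has probability $O(1/p+1/\log Y)$. Hence the expectation of
$\log(\N\q_S(f)/\N\q(f,b))$ is
\[
\ll\sum_{p\mid\N\q(f)}\Bigl(\frac1p+\frac1{\log Y}\Bigr)\log p\ll\log\log Y,
\]
and Markov's inequality applies.

(b) The equations of $Z$, restricted to the line, have no common zero. Eliminating
$x$ gives a nonzero integer of size $Y^{O(1)}$ that is divisible by every prime
factor of every possible $\q$. So there are $O(Y^\eps)$ possibilities for $\q$.
For $x$ in a given class modulo $\p^{j-1}$, the forms $f+xb$ lie in a single coset
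$D$. If $b$ is transversal, then those lying in $U_{\p,j}$ come from $O(1)$ classes
of $x$ modulo $\p^j$. By induction on $j\le6$, each $\p^j\|\q$ allows $O(1)$
classes of $x$.
\end{proof}

Let $\VV(S)$ be the reciprocal of the covolume of $S^0$ for $\|\cdot\|$. We first
record a uniform version of the usual geometric sieve.

\begin{lemma}\label{lek}
Let $S$ be a slice such that $S^0$ has a $\Z$-basis of vectors with
$\|b_i\|\ll1/L$, where $1\le L\le Y^{O(1)}$. Then for $M\ge1$,
\[
\#\{f\in S\cap V_0\setminus Z:\|f\|\ll1,\ \N\rad\q(f)>M\}
\ll Y^\eps\,\VV(S)\,(M^{-1}+L^{-n}).
\]
\end{lemma}

\begin{proof}
The ball contains $O(\VV(S))$ points of $S\cap V_0$, so we may assume $L>\log Y$.
By Lemma~\ref{lline}(a) with $B_i=\log Y$, it is enough to count the $f$ for which
a fixed $b$ with $\|b\|\ll L^{-1}\log Y$ is generic. Let
$I=\{x\in\O:|x|\le L/\log Y\}$. Each $f$ can be written in $\#I$ ways as $f_0+xb$,
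with $x\in I$ and $\|f_0\|\ll1$. There are $O(\VV(S))$ choices of $f_0$. For each
of them, Lemma~\ref{lline}(b) leaves $O(Y^\eps(1+\#I/M))$ choices of $x$.
\end{proof}

In $V$ itself this argument saves a factor of at most $T$. The next proposition
saves more, and this is what takes the final error below $Y^9$.

\begin{proposition}\label{ptail}
Suppose that $s_1,s_2\gg1$ and $T\gg T_1$, and put $M=T^{1+\kappa}$. Then
\[
\#\{f\in V_0\setminus Z:\|f\|\ll1,\ \N\q(f)>M\}\ll Y^{10+\eps}/M.
\]
\end{proposition}

\begin{proof}
Put $L=T^{1/n}$, $R=L^{1/3}$, and $Q=L^\kappa$. Note that $\|b\|\ll|b|/L$ for all
$b$. Call $f$ {\it special} if $\xi\cdot f=0$ for some nonzero $\xi\in\O^{10}$ with
$|\xi|\le Q\log Y$. There are $O(Y^\eps T^{10\kappa})$ such $\xi$.

Let $S$ be the hyperplane defined by one of them. The vectors $\xi_je_i-\xi_ie_j$
(where the $e_i$ now denote the monomials), multiplied by a basis of $\O$, show that
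$S^0$ has a basis with norms $\ll QL^{-1}\log Y$. One coefficient of $f\in S$ is
determined by the others, so $\VV(S)\ll Y^{10}/T$. As $\N\rad\q(f)>M^{1/6}$,
Lemma~\ref{lek} bounds the number of special forms in our count by
$Y^{10+\eps}T^{10\kappa-7/6}\ll Y^{10+\eps}/M$.

Let $\mathcal N$ be the number of nonspecial forms in our count, and let $f$ be one
of them. There are $\gg R^n/\log R$ principal prime ideals with norm in
$[R^n,2R^n]$. For each, fix a generator $r$ whose conjugates all have size
$\asymp R$. Each of the nonzero numbers $\xi\cdot f$ above, and also $\q(f)$, is
divisible by $O(1)$ of the $r$. Since $T^{10\kappa}\le T^{1/7}$ and $R^n=T^{1/3}$,
at least half of the $r$ divide none of them. Fix such an $r$, and let
\[
\Lambda=\{b\in V(\O):\mbox{$b$ is congruent modulo $r$ to a multiple of $f$}\}.
\]
This lattice has index $\asymp R^{9n}$. Up to a fixed integer factor, the vectors
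of its dual lattice have the form $\xi/r$ with $\xi\in\O^{10}$ and
$r\mid\xi\cdot f$. So the nonzero ones have length $\gg QR^{-1}\log Y$. By
transference, $\Lambda$ has a reduced $\Z$-basis with $|b_i|\ll R/(Q\log Y)$.

We have $\q(f/r)=\q(f)$, because the sets $U_{\p,j}$ are stable under units. Apply
Lemma~\ref{lline}(a) to $f/r$, with $S=V$, the vectors $b_i$, and
$B_i=R/(Q|b_i|)$. We obtain $\gg(R/Q)^{10n}R^{-9n}$ nonzero vectors $b\in\Lambda$,
with $|b|\ll R/Q$, that are generic for $f/r$. They are too short to be divisible
by $r$. Hence $f\equiv mb\pmod r$ for all $m$ in some nonzero class modulo $r$.

Put $L_1=LQ/R$. This class contains $\gg(L_1/R)^n$ elements $m\in\O$ with
$|m|\le L_1$. For each of them,
\[
\frac fr=f_0+\frac mr\,b,\qquad\mbox{where }f_0\in V_0\mbox{ and }\|f_0\|\ll\frac1R .
\]
The quadruple $(r,b,m,f_0)$ determines $f$. The number of quadruples obtained is
therefore
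\begin{equation}\label{lower}
\gg\mathcal N\,Y^{-\eps}(R/Q)^{10n}R^{-9n}L_1^n .
\end{equation}

We now bound this number from above. There are $O((R/Q)^{10n})$ choices of $b$ and
$O(Y^{10}R^{-10n})$ choices of $f_0$. Given these, Lemma~\ref{lline}(b) places
$m/r$ in one of $O(Y^\eps)$ residue classes, with moduli $\q$ of norm at least
$MY^{-\eps}$. Each class confines $(m,r)$ to an $\O$-submodule of $\O^2$ of index
$\N\q$. Distinct pairs $(m,r)$ are linearly independent over $K$, because
$r\nmid m$. If the submodule contains two of them, then it has a $\Z$-basis in a
bounded multiple of the box $|m|\le L_1$, $|r|\le R$. So it contains
$O(1+(RL_1)^n/\N\q)$ of our pairs. As $(RL_1)^n=M$, the number of quadruples is
\[
\ll Y^\eps(R/Q)^{10n}\,Y^{10}R^{-10n}.
\]
Comparing this with \eqref{lower} gives
$\mathcal N\ll Y^{10+\eps}(RL_1)^{-n}=Y^{10+\eps}/M$.
\end{proof}

\subsection{Counting in slices and in the main body}\label{smain}

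\begin{lemma}\label{lslice}
Let $S$ be $S_a$ or $S_{c,d}$, and let $L$ be as in Lemma~$\ref{lek}$. Then
\[
\sum_{f\in S(K),\ \Delta(f)\ne0}\phi_g(f)=\int_{S(\A)}\phi_g+O(Y^\eps\,\VV(S)L^{-1/8}).
\]
\end{lemma}

\begin{proof}
We may assume that $S(K_\infty)$ meets the ball $\|f\|\ll1$. Expand the finite part
of $\phi_g$ as $\sum_\fm w_0\prod_{\p\mid\fm}(w_\p-1)$, over squarefree $\fm$, and
truncate at $\N\fm\le M:=L^{1/8}$. The term $\fm$ is periodic modulo a lattice
whose cells have diameter $O(M^6/L)$. So its sum differs from its integral by
$O(Y^\eps\VV(S)M^6/L)$. In the sharp case we use here that the $\eta$-neighborhood
of a real hypersurface of bounded degree meets a bounded ball in volume
$O(\eta)$~\cite{Wo}. There are $O(M)$ terms.

The forms with $\Delta=0$ number $O(\VV(S)/L)$, and the truncated weight is
$O(M^{1+\eps})$ on them. For the other forms, Lemma~\ref{lek} bounds the effect of
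the truncation by $Y^\eps\VV(S)/M$. By Lemma~\ref{lgeom}, its effect on the integral
is $\ll\VV(S)\sum_{\N\fm>M}\N\fm^{\eps-2}\,\N(\fm,cd)\ll Y^\eps\VV(S)/M$, where we
read $cd=1$ for $S=S_a$.
\end{proof}

The main body requires two bounds on Fourier transforms.

\begin{lemma}\label{lorbit}
For good $\p$, a character of $V(\O_\p)$ of conductor $\p^j$ has $\gg\N\p^{3j}$
conjugates under $\GL_3(\O_\p)$.
\end{lemma}

\begin{proof}
In characteristic zero, a subalgebra of $\mathfrak{sl}_3$ of dimension at least $6$
contains a Borel subalgebra, and so kills no nonzero $\xi\in V^*$. Thus
$X\mapsto X\xi$ has rank at least $3$, and this remains true modulo good primes.
The stabilizer of $\xi$ in $\GL_3$ modulo $\p$ then has dimension at most $6$ and
bounded degree, which proves the case $j=1$. The elements $1+\pi^jX$ show that each
point of the orbit modulo $\p^j$ has at least $\N\p^3$ lifts in the orbit modulo
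$\p^{j+1}$.
\end{proof}

In the sharp case, for $0<\eta\le1$, choose smooth functions
$\Phi^-\le\Phi_\infty\le\Phi^+$ with $\int(\Phi^+-\Phi^-)\ll\eta$. We take each to
be a product of a function of $A$ and a function of $B$, with bounded support,
bounded variation, and $j$-th derivatives $O(\eta^{-j})$. Let
$\phi^-\le\phi_\infty\le\phi^+$ be the corresponding functions on $V(\R)$.

\begin{lemma}\label{ldecay}
Uniformly in $\eta$, we have $\widehat{\phi^\pm}(\zeta)\ll|\zeta|^{-4/3}$.
\end{lemma}

\begin{proof}
We may assume $|\zeta|\ge1$. Up to a constant, the transform is
\[
\iint\theta(h)\,\Phi^\pm(A,B)\,e^{2\pi i(\ell_0(h)+A\ell_1(h)+B\ell_2(h))}\,dh\,dA\,dB,
\]
where the phase is $\langle\zeta,h\cdot F_{A,B}\rangle$. Its gradient in $(h,A,B)$
has size $\asymp|\zeta|$, because $\mathcal J\ne0$. Use a smooth cutoff to separate
the region where $|\ell_1|+|\ell_2|$ is at most a small multiple of $|\zeta|$. There
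the gradient in $h$ is $\gg|\zeta|$, and integration by parts in $h$ gives
$O(|\zeta|^{-2})$.

Elsewhere, integration in $A$ and $B$ gives the bound
$|\zeta|^{-1}\sum_{i=1,2}\min\{1,|\ell_i(h)|^{-1}\}$. Identify $G(\R)$ with
$\SL_3(\R)$. Then $\ell_i$ is a cubic form in the entries of $h$, and its norm is
$\asymp|\zeta|$ since the translates of any nonzero vector span $V$. So the set of
$h$ in the support of $\theta$ with $|\ell_i(h)|\le x|\zeta|$ has measure
$O(x^{1/3})$. The remaining integral is thus $O(|\zeta|^{-1-1/3})$.
\end{proof}

\begin{proposition}\label{pmain}
If $s_1,s_2\gg1$ and $T\gg T_1$, then
$\Theta(g)=c_0Y^{10}+O(Y^{10+\eps}T^{-1-\kappa})$.
\end{proposition}

\begin{proof}
Here $\Theta(g)$ is a sum over all nonsingular forms. Put $M=T^{1+\kappa}$ and
$L=T^{1/n}$. By Proposition~\ref{ptail}, we may replace the finite part of $\phi_g$
by $\sum_{\N\q\le M}w_\q$.

Next we add the singular forms to the sum. Pila~\cite{Pi} proved that an
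irreducible affine variety of dimension $m$ and degree $d$ has
$O(L^{m-1+1/d+\eps})$ integer points in a cube of side $L$, uniformly in its
coefficients. We apply this to the components of the restrictions of scalars of
$\{\Delta=0\}$ and $Z$, which are nonlinear by Lemma~\ref{lgeom}. Our box is covered
by $O(Y^{10}/T^{10})$ cubes. So it contains $O(Y^{10+\eps}T^{-1}L^{-1/2})$ singular
forms and $O(Y^{10+\eps}T^{-2}L^{-1/2})$ forms in $Z$. The truncated weight is
$O(Y^\eps)$ off $Z$ and $O(M^{1+\eps})$ on $Z$. Both contributions are acceptable,
since $2\kappa\le1/(2n)$.

For each $\q$, we apply Poisson summation to the positive and negative parts of
$w_\q$; let $W$ be one of them. In the sharp case we first replace $\phi_\infty$ by
$\phi^\pm$ with $\eta=\N\q/M$, to obtain upper and lower bounds. The zero
frequencies contribute $c_0Y^{10}$, with an error
\[
\ll Y^{10+\eps}\Bigl(\sum_{\N\q>M}\N\q^\eps\mu(\q)+\sum_{\N\q\le M}\mu(\q)\frac{\N\q}M\Bigr)
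\ll\frac{Y^{10+\eps}}M.
\]

The nonzero frequencies $\xi$ lie in $\q^{-1}$ times a fixed lattice. The
archimedean transform at $\xi$ is $\ll Y^{10}(T|\xi|^n)^{-4/3}$, by smoothness or by
Lemma~\ref{ldecay}. By repeated integration by parts, the $\xi$ with
$|\xi|^n>Y^\eps T^\kappa/\N\q$ are negligible. This leaves
$O(Y^\eps T^{10\kappa})$ frequencies.

A nonzero coordinate of $\xi$ has norm $\ll|\xi|^n$, so the part of the conductor of
$\xi$ at good primes has norm $\gg|\xi|^{-n}$. Now $W$ is invariant under
$\GL_3(\O_\p)$ for $\p\mid\q$, and has mean square $\ll Y^\eps\mu(\q)$. Parseval's
identity and Lemma~\ref{lorbit} therefore bound its Fourier coefficient at $\xi$ by
$Y^\eps\mu(\q)^{1/2}|\xi|^{3n/2}$. So the nonzero frequencies contribute
\[
\ll Y^{10+\eps}\,T^{-4/3+11\kappa}\sum_{\N\q\le M}\mu(\q)^{1/2}\ll Y^{10+\eps}T^{-1-\kappa}.
\]
\end{proof}

\subsection{The number of forms with a rational flex is negligible (Proof of Lemma~\ref{lflex})}\label{sflex}

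The nonsingular forms with a rational flex and invariants $(A,B)$ make up the orbit
of $F_{A,B}$, which has a flex at $e_1$. This orbit contributes at most
\begin{equation}\label{flexint}
\int_{h(e_1,g)\ge T_0}|\phi_g(F_{A,B})|\,dg .
\end{equation}
We show that \eqref{flexint} is $O(Y^\eps)$, and that it vanishes for all but
$O(Y^{8.55+\eps})$ pairs $(A,B)$.

Suppose that $a_{300}=a_{210}=a_{120}=0$, and put $c=a_{201}$ and $m=a_{030}$. A
diagonal substitution turns the form into a Weierstrass equation with coefficients
\[
(a_1,a_2,a_3,a_4,a_6)=(a_{111},\,-c\,a_{021},\,-cm\,a_{102},\,c^2m\,a_{012},\,-c^3m^2a_{003}).
\]
The usual formula for the discriminant then shows that $c^3m^2$ divides $\Delta$ as
an integral polynomial.

For the first claim, it suffices to show that $F_{A,B}$ has
$O((1+v_\p(\Delta))^2)$ integral models at each $\p\mid\Delta$. Write $v=v_\p$ and
$\psi(y,z)=y^3+Ayz^2+Bz^3=\prod(y-\vartheta_iz)$. By the Iwasawa decomposition, each
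model arises from a substitution $y\mapsto\nu y+rz$, $x\mapsto\nu(cx+\ell(y,z))$.
Here $c$ and $\nu$ are powers of $\pi$, the element $r$ is taken modulo $\nu$, and
the linear form $\ell$ is taken modulo $c$. The model is
\[
cx^2z+2xz\ell+(\ell^2z-\Psi)/c,\qquad\mbox{where }\Psi=\nu^{-2}\psi(\nu y+rz,z).
\]
Since $m=-\nu/c$ and $c^3m^2\mid\Delta$, there are at most $(1+v(\Delta))^2$ choices
of $(c,\nu)$.

Let $\p$ be good. Then $\ell$ and $\Psi$ are integral, so
$\sum_i\min\{v(\nu),v(r-\vartheta_i)\}\ge2v(\nu)$. By minimality, some
$v(r-\vartheta_i)$ is less than $2$. Hence some $v(r-\vartheta_i)$ exceeds
$v(\nu)-1$, which leaves at most three choices of $r$. The congruence
$\ell^2z\equiv\Psi\pmod c$ has at most two solutions unless $\p^2\mid\Psi$, and
$\p^2\mid\Psi$ would contradict minimality. At a bad prime, both
$\min_iv(r-\vartheta_i)$ and the valuation of the content of $\Psi$ are bounded
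above, because $\Sigma_\p$ is compact and avoids $0$. The same argument, applied to
the integral forms $2\ell$ and $4\Psi$, then leaves $O(1)$ choices of $r$ and
$\ell$. This proves the first claim.

Now suppose that the integrand of \eqref{flexint} is nonzero at $g=utk$. The
coefficients $c,m$ of $\lambda^{-1}(ut)^{-1}F_{A,B}$ are ideles with
$|c^3m|_\A=Y^{-3}h(e_1,g)^{-1}$. They define integral ideals $\fc,\fm$, and
$\fs:=\fc^3\fm^2$ divides $\Delta=\Delta(F_{A,B})$. At infinity all coefficients of
this form are bounded, so $Y^{-12}|\N\Delta|\ll|c^3m|_\infty$. Therefore
\[
|\N\Delta|\ll D_\fs:=Y^9T_0^{-1}\N\fs .
\]
There are $O(Y^6)$ pairs with $A=0$. Fix one of the $O(Y^4)$ nonzero values of $A$.

Suppose first that $\N(\fc\fm)\le Y^4$. Dividing each $|\Delta|_v$, $v\mid\infty$,
into dyadic ranges places $B$ in $O(Y^\eps)$ boxes in $K_\infty$, each of volume
$O(D_\fs^{1/2})$. The condition $\fs\mid\Delta$ places $B$ in $O(Y^\eps)$ classes
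modulo an ideal of norm $\gg\N\fs/\N(\fs,A^3)^{1/2}$. So the number of $B$ is
\[
\ll Y^\eps\sum_{\N(\fc\fm)\le Y^4}
\Bigl(1+Y^{9/2}T_0^{-1/2}\Bigl(\frac{\N(\fs,A^3)}{\N\fs}\Bigr)^{1/2}\Bigr)\ll Y^{4.55+\eps}.
\]
The last step uses an Euler product over squarefull $\fs$. Its factors are
$1+O(1/\N\p)$ for $\p\nmid A$ and $O(v_\p(A))$ for $\p\mid A$.

Suppose next that $\N(\fc\fm)>Y^4$. Then $(\Delta)$ is a square times an ideal of
norm $O(Y^4)$. So there are $O(Y^4)$ possibilities for the quadratic algebra
$K[\sqrt{-3\Delta}]$. In it, $36B+\sqrt{-3\Delta}$ is an integral element of height
$Y^{O(1)}$ and relative norm $-192A^3$. It generates one of $O(Y^\eps)$ ideals, and
there are $(\log Y)^{O(1)}$ units of height $Y^{O(1)}$. This leaves
$O(Y^{4+\eps})$ values of $B$, and Lemma~\ref{lflex} follows. $\Box$

\subsection{The contribution of the cusp (Proof of Theorem~\ref{thcount})}

We divide $G(K)\backslash G(\A)$ into three parts according to the size of $h(g)$.
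By \eqref{siegel}, \eqref{minima}, and Proposition~\ref{pmain},
\begin{equation}\label{partI}
\int_{h(g)\ge T_1}(\Theta(g)-c_0Y^{10})\,dg\ll Y^{9+\eps}T_1^{-\kappa}.
\end{equation}

\begin{proposition}\label{pII}
There is a constant $\beta_1$, independent of $\tau$, such that
\[
\int_{T_0\le h(g)<T_1}(\Theta(g)-c_0Y^{10})\,dg
=Y^9\bigl(\sigma\phi_1(0)\log T_0^{-1}+\beta_1\bigr)+O(Y^{9+\eps}T_1^{-\kappa}).
\]
\end{proposition}

\begin{proof}
For $a\in\A^\times/K^\times$, put $\rho(a)=|a|_\A^{-1}\sum_{x\in K}\phi_1(x/a)-c_0$.
By Lemma~\ref{lgeom}, $\phi_1$ is bounded, and it has compact support. So
$\rho(a)\ll1+|a|_\A^{-1}$, and $\rho(a)=\phi_1(0)|a|_\A^{-1}-c_0$ when $|a|_\A$ is
small.

Let $g$ be reduced, with $T_0\le T\le T_1$ and $1\ll s_2\le Y^{1/2}$. Then $s_1$ is
large, and every width but the first is $\gg Ts_1\ge Y^{1/4}T^{1/2}\ge Y^{1/5}$.
Apply Lemma~\ref{lslice}, with $L=Y^{1/(5n)}$, to the $O(1+T)$ slices $S_x$ that meet
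the support of $\phi_g$. Each has $\VV(S_x)\asymp Y^{10}/T$, so
\begin{equation}\label{sliced}
\Theta(g)-c_0Y^{10}=Y^{10}\rho(a(g))+O\bigl(Y^{10-1/(40n)+\eps}(1+T^{-1})\bigr).
\end{equation}
Given $a$ of large norm, we may take $Y=|a|_\A^{50n}$ and choose such a $g$ with
$a(g)=a$. Then \eqref{sliced} and Proposition~\ref{pmain} both apply. As $\rho$ does
not depend on $Y$, comparing them gives
\begin{equation}\label{rho}
\rho(a)\ll|a|_\A^{-1-\kappa+\eps}\qquad(|a|_\A\ge1).
\end{equation}

Let $\mathcal D\subset\PP(K)\backslash G(\A)$ be the image of the elements $g$
considered in \eqref{sliced}. By \eqref{minima}, $e_1$ is their only point of height
at most $T_1$. So $\mathcal D$ injects into $G(K)\backslash G(\A)$. Consider the
complement of $\mathcal D$ in either of the sets
\[
\{T_0\le h(g)<T_1\}\subset G(K)\backslash G(\A),\qquad
\{T_0\le T<T_1\}\subset\PP(K)\backslash G(\A).
\]
It is covered by reduced elements with $T\ll T_1$ and $s_2>Y^{1/2}$, and so has
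measure $O(T_1Y^{-3/2})$. In the first case at most four widths are less than $1$,
and all are $\gg T_0$, so that $\Theta\ll Y^{10+\eps}T_0^{-4}$. In the second case
$\rho\ll T_0^{-1}$. Both complements thus contribute $O(Y^{8.92+\eps})$. The error in
\eqref{sliced} integrates to $O(Y^{9-1/(40n)+\eps}T_1)$.

Let $d^\times a$ be the Haar measure on $\A^\times/K^\times$ whose image under the
norm is $dT/T$. By the Iwasawa decomposition and \eqref{siegel}, what remains is
\[
\sigma Y^9\int_{T_0\le|a|_\A<T_1}\rho(a)\,|a|_\A\,d^\times a .
\]
The proposition now follows from \eqref{rho} and the formula for $\rho$ at small
$|a|_\A$.
\end{proof}

\begin{proposition}\label{pIII}
There are constants $\alpha'$ and $\beta_2$, independent of $\tau$, such that
\[
\int_{h(g)<T_0}\Theta(g)\,dg=Y^9\bigl(\alpha'\log(T_0Y^2)+\beta_2\bigr)+O(Y^{9-1/(320n)+\eps}).
\]
\end{proposition}

\begin{proof}
Suppose that $f$ contributes to $\Theta(g)$ and that $h(e,g)<T_0$. Then $f(e)=0$ by
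the product formula. The point $e$ is unique. Indeed, if there were two such points,
then after reduction \eqref{minima} would give $Ys_1/s_2\ll T_0$. This forces
$a_{300}=a_{210}=a_{120}=a_{030}=0$, so $f$ would be singular.

By the definition of $\Theta$, the point $e$ is not a flex. Together with its tangent
line it forms a rational flag. Our integral therefore unfolds to
\[
\int_{\substack{g\in\BB(K)\backslash G(\A)\\T<T_0}}\ \sum_{c,d\in K^\times}\
\sum_{f\in S_{c,d}(K),\ \Delta(f)\neq0}\phi_g(f)\,dg .
\]

Take $g$ reduced. There are $O(Y^2/(s_1s_2))$ relevant pairs $(c,d)$, and none unless
$s_1,s_2\ll Y$. As $s_1^2s_2>Y/T_0$, we then have
\[
s_1\gg T_0^{-1/2},\qquad Ys_2\gg T_0^{-1},\qquad Ys_1s_2^2\gg T_0^{-2}.
\]
So the last six widths are all $\gg T_0^{-1/2}$. The element $u$ acts triangularly on
these six coefficients. Hence the Gram--Schmidt lengths of the coordinate basis of
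$S_{c,d}^0$, suitably ordered, are $\asymp({\rm width})^{-1/n}$. After size reduction,
Lemma~\ref{lslice} applies with $L=T_0^{-1/(2n)}$ and
$\VV(S_{c,d})\asymp Y^6s_1^4s_2^3$. The total error is
\[
\ll Y^\eps T_0^{1/(16n)}\iint_{Y^{-1}\ll s_1,s_2\ll Y}Y^8s_1\,d^\times s_1\,d^\times s_2
\ll Y^{9-1/(320n)+\eps}.
\]

For ideles $\gamma,\delta$, let $\phi_2(\gamma,\delta)$ be the integral of $\phi$ over
the adelic forms with $a_{300}=a_{210}=0$, $a_{201}=\gamma$, and $a_{120}=\delta$. The
main term for $S_{c,d}$ is $Y^6s_1^4s_2^3\phi_2(\gamma,\delta)$, where
$\gamma=ct_2/(\lambda t_1)$ and $\delta=dt_3/(\lambda t_2)$. The sum over $(c,d)$
unfolds the integral over the torus. We obtain a constant times
\begin{equation}\label{tate}
Y^9\int_{|\gamma^2\delta|_\A>1/(T_0Y^2)}\phi_2(\gamma,\delta)\,|\gamma^2\delta|_\A\,d^\times\gamma\,d^\times\delta .
\end{equation}

By $G(\O_\p)$-invariance, the finite part of $\phi_2$ is a function $\nu(\fc,\fd)$ of
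the ideals defined by $\gamma$ and $\delta$, and these must be integral. By
Lemma~\ref{lgeom}, its factor at $\p$ is $1+O(\N\p^{-2})$ if $\p\nmid\fc\fd$, and
$1+O(\N\p^{-1})$ otherwise. Hence $\sum\nu(\fc,\fd)\N(\fc^2\fd)^{-s}$ is $\zeta_K(s)$
times a Dirichlet series that converges absolutely for $\Re s>1/2$. Convolving with
the standard estimate for $\sum_{\N\fd<x}\N\fd^{-1}$, we find constants $k_1,k_2$ with
\[
\mathcal S(x):=\sum_{\N(\fc^2\fd)<x}\frac{\nu(\fc,\fd)}{\N(\fc^2\fd)}
=k_1\log x+k_2+O(x^{-1/(4n)})\qquad\mbox{for all }x>0 .
\]
The integral in \eqref{tate} is the archimedean integral of
$\phi_{2,\infty}(\gamma,\delta)\,|\gamma^2\delta|_\infty\,\mathcal S(T_0Y^2|\gamma^2\delta|_\infty)$.
As $\phi_{2,\infty}$ is bounded and has bounded support, we may substitute the
expansion of $\mathcal S$ and integrate term by term.
\end{proof}

The set $h(g)<T_0$ has measure $O(T_0/Y)$, and $T_1^{-\kappa}=Y^{-1/(3500n^2)}$. So
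Lemma~\ref{lflex}, \eqref{partI}, and Propositions~\ref{pII} and~\ref{pIII} give
\[
N(\phi;Y)=c_0Y^{10}+Y^9\Bigl(\bigl(\tau\sigma\phi_1(0)+(2-\tau)\alpha'\bigr)\log Y+\beta_1+\beta_2\Bigr)
+O\bigl(Y^{9-1/(4000n^2)}\bigr).
\]
This holds for both values of $\tau$, and the left side does not depend on $\tau$.
Hence $\alpha'=\sigma\phi_1(0)$. Theorem~\ref{thcount} follows, with
$\beta=\beta_1+\beta_2$.

\section{Lower order terms in the number of $3$-Selmer elements}

\subsection{Ternary cubic forms and $3$-Selmer elements}\label{sparam}

A form over a field is {\it soluble} if it has a nontrivial zero there. We use the
following known facts about $E=E_{A,B}$. For (a) and (b), see
\cite[Theorem~2.5, Remarks~2.7 and~2.8]{Fi} and \cite[\S3.1]{BS}. Part (c) follows,
by scaling, from the minimisation theorem of Cremona, Fisher, and Stoll~\cite{CFS}.
\begin{itemize}
\item[(a)] Over a field $k$ of characteristic zero, the $G(k)$-orbits of soluble forms
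with invariants $(A,B)$ correspond to $E(k)/3E(k)$. Every form with these invariants
has stabilizer $E(k)[3]$.
\item[(b)] The $G(K)$-orbits of everywhere locally soluble forms with invariants $(A,B)$
correspond to $S_3(E)$. The strongly irreducible ones correspond to the nonzero
elements.
\item[(c)] A soluble nonsingular form over $K_\p$ with $A,B\in\O_\p$ is
$G(K_\p)$-equivalent to an integral form.
\end{itemize}

\subsection{Weights given by an Euler characteristic}

Fix any prime $\p$ and a nonsingular $f\in V(K_\p)$. If the rows of $\gamma$ are a
basis of a lattice $\Lambda\subset K_\p^3$, put $f_\Lambda=\gamma\cdot f$. Up to
$G(\O_\p)$, this depends only on the homothety class of $\Lambda$. Let $\LL$ be the
set of $\Lambda$ for which $f_\Lambda$ is integral. Its homothety classes span a finite
subcomplex of the Bruhat--Tits building. The next lemma is an instance of the
contractibility of convex sets of lattices (compare Faltings~\cite{Fa}).

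\begin{lemma}\label{leuler}
If $\LL$ is nonempty, then this complex has Euler characteristic $1$.
\end{lemma}

\begin{proof}
We first show that $\LL$ is closed under sums. Any two lattices are diagonal in a
common basis. A diagonal lattice with exponents $(m_1,m_2,m_3)$ lies in $\LL$ exactly
when
\[
v_\p(a_{ijk})+(i-1)m_1+(j-1)m_2+(k-1)m_3\ge0\qquad\mbox{for all }i+j+k=3 .
\]
In each inequality, at most one of the $m$'s has a positive coefficient. So the
solutions are closed under coordinatewise minimum, as required.

Fix $\Lambda_0\in\LL$, and represent each class by its smallest member containing
$\Lambda_0$. The representatives of the vertices of a simplex form a chain. The
simplices whose largest member is $\Lambda$ correspond to the chains, possibly empty, in
\[
\{\Lambda'\in\LL:\pi\Lambda+\Lambda_0\subseteq\Lambda'\subsetneq\Lambda\}.
\]
If $\Lambda\ne\Lambda_0$, then by Nakayama's lemma this set has the least element
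$\pi\Lambda+\Lambda_0$. Adding or removing that element shows that the alternating
count of chains is $0$. If $\Lambda=\Lambda_0$, the count is $1$.
\end{proof}

We now divide the Euler characteristic among the vertices. Let $f\in V(\O_\p)$,
corresponding to the standard lattice. Each edge can be oriented in exactly one way
from a lattice to a sublattice of index $\N\p$. The form $f(x,y,\pi z)/\pi$ is integral
exactly when $z\mid\bar f$. So the edges leaving $f$ correspond to the rational lines
dividing $\bar f$; let $l(f)$ be their number.

The triangles at $f$ correspond to certain rational flags $P\in\ell$ modulo $\p$, which
we call the {\it flags of $f$}. In coordinates with $P=e_1$ and $\ell=\{z=0\}$, the
condition is
\[
\pi^2\mid a_{300},\qquad\pi\mid a_{210},\,a_{120},\,a_{030},\,a_{201}.
\]
In particular $P$ is a singular point of $\bar f$. If $\ell^2\mid\bar f$, then the binary
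cubic $f_\ell:=f(x,y,0)/\pi\bmod\p$ on $\ell$ is well defined up to a scalar. It is also
the reduction of $f(x,y,\pi z)/\pi$, and the flags of $f$ on $\ell$ correspond to its
rational zeros.

Call a flag {\it light} if $\ell^2\mid\bar f$ and $P$ is a simple zero of $f_\ell$. Put
$(b_1,b_2,b_3)=(a_{210}/\pi,a_{021},a_{102})$. Then the flag is light exactly when
$a_{111}\equiv b_2\equiv0$ and $b_1\not\equiv0$ modulo $\p$. The next vertex of the
triangle is $f(y,z,\pi x)/\pi$, with the flag again in standard position. Passing to it
fixes $a_{111}$ and permutes the $b_i$ cyclically. Hence a triangle is light at no more
than one of its vertices.

Divide a unit weight for each triangle equally among the vertices where it is not
light, and let $t(f)$ be the total received by $f$. By the description above, $l(f)$ and
$t(f)$ make sense for all $f\in V(\O_\p)$. They depend only on $f$ modulo $\p^2$, and
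they are invariant under $G(\O_\p)$ and $\O_\p^\times$. Define
\[
w_\p(f):=\begin{cases}1-l(f)+t(f)&\mbox{if $f$ is integral and soluble, and }(A(f),B(f))\in\Sigma_\p,\\
0&\mbox{otherwise.}\end{cases}
\]
By Lemma~\ref{leuler} and \S\ref{sparam}(c), every nonsingular $f\in V(K_\p)$ satisfies
\begin{equation}\label{orbp}
\int_{G(K_\p)}w_\p(g^{-1}f)\,dg=\begin{cases}\Phi_\p(A(f),B(f))&\mbox{if $f$ is soluble,}\\
0&\mbox{otherwise.}\end{cases}
\end{equation}

\begin{proposition}\label{padm}
The weights $(w_\p)$ are admissible.
\end{proposition}

\begin{proof}
A cubic with $(A,B)\neq(0,0)$ has no triple point. If it has a $K_\p$-point, then it
has a smooth one, since we can project from a rational double point. So among such
cubics solubility is an open condition. Insolubility is open by the compactness of
$\P^2(K_\p)$. Thus every $w_\p$ is locally constant.

Now let $\p$ have large residue characteristic, with $\Sigma_\p$ one of the two standard
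sets. Call $f$ minimal if its invariants are. No integral model of a minimal form
vanishes modulo $\p$. So $\bar f\ne0$, and $f_\ell\neq0$ whenever $\ell^2\mid\bar f$.
Therefore $l(f)\le3$, and each line carries at most three flags. If $\bar f\notin Z$,
then $l(f)=t(f)=0$, the invariants lie in $\Sigma_\p$, and $\bar f$ has a smooth rational
point. This proves (W1).

We claim that the solubility of a minimal form depends only on its class modulo $\p^2$.
This is clear if $\bar f$ has a smooth rational point or has no rational point. Otherwise
$\bar f$ is either a triple line or a union of three conjugate concurrent lines. If
$\bar f=\ell^3$, then $f$ is soluble when $f_\ell$ has a simple rational zero, and
insoluble when $f_\ell$ has no rational zero.

There remain the case where $f_\ell$ has a triple zero and the case of three concurrent
lines. In both, every $K_\p$-point reduces to one particular triple point of $\bar f$,
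which we move to $e_1$. Solubility then requires $\pi^2\mid a_{300}$. When this holds,
\[
\frac{f(x,\pi y,\pi z)}{\pi^2}\equiv
x^2\Bigl(\frac{a_{300}}{\pi^2}x+\frac{a_{210}}\pi y+\frac{a_{201}}\pi z\Bigr)\pmod\p ,
\]
and the right side is nonzero by minimality. So there is a zero with $x$ a unit exactly
when $(a_{210},a_{201})\not\equiv0\pmod{\p^2}$. This proves the claim.

It follows that on each coset modulo $\p^2$, the function $w_\p$ is a constant times
$\Phi_\p(A(f),B(f))$. This gives (W2). On any coset $f_1+\p^jV(\O_\p)$, the valuations of
$A$ and $B$ are constant away from a hypersurface of degree at most $10$ in the sense of
(W3): divide $A(f_1+\pi^jf)$ and $B(f_1+\pi^jf)$ by their contents. This gives (W3) for
$j\ge2$, and (W1) gives it for $j=0$.

For $j=1$ we have $w_\p=0$ if $\bar f=0$. Otherwise we must show that the product of
$1-l+t$ and the indicator of solubility is constant away from a hypersurface of bounded
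degree.

Suppose that $\bar f$ is reduced. It has at most three singular points $P$. For each
rational one, the condition $\pi^2\mid f(P)$ defines a hyperplane in the coset. Away from
these hyperplanes $f$ has no flags, and it is soluble exactly when $\bar f$ has a smooth
rational point.

Suppose that $\bar f=\ell^2\ell'$. Remove the hypersurface ${\rm disc}(f_\ell)=0$. If
$\ell'\ne\ell$, remove also the hyperplane attached to $P=\ell\cap\ell'$. On what is left
all flags are light, so $t(f)=0$. If $\ell'\neq\ell$, then $f$ is soluble and
$1-l+t=-1$. If $\ell'=\ell$, then $1-l+t=0$. This completes the proof of (W3).
\end{proof}

\subsection{Computation of the local masses (Proofs of Theorems~\ref{thQ}, \ref{thK}, and~\ref{thgen})}

For these weights, \eqref{orbinf}, \eqref{orbp}, and \S\ref{sparam} give
\[
N(\phi;Y)=\sum_{(A,B)}\Phi(\lambda^{-4}A,\lambda^{-6}B)\,\frac{\#S_3(E_{A,B})-1}{\#E_{A,B}(K)[3]}.
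\]
The denominator may be dropped at a cost of $O(Y^{6+\eps})$. Indeed, the abscissa $x$ of
a point of order $3$ satisfies $3x^4+6Ax^2+12Bx=A^2$, so $3x\in\O$ and $|x|\ll Y^{2/n}$.
Either $x=A=0$, or $x$ and $A$ determine $B$. So there are $O(Y^6)$ such curves. For each
of them $E[3]$ is an extension of $\mu_3$ by $\Z/3\Z$, and descent gives
$\#S_3(E)\ll C^{\#\{\p\mid\Delta\}}\ll Y^\eps$.

We also have
\begin{equation}\label{curves}
\sum_{(A,B)}\Phi(\lambda^{-4}A,\lambda^{-6}B)=\frac{Y^{10}}{|D_K|}\prod_v\int\Phi_v+O(Y^{6+\eps}),
\end{equation}
where the infinite places are treated as a single factor. To see this, discard the pairs
with $A\Delta=0$ and apply M\"obius inversion at the good primes. Each resulting
condition has the form $A\in\fm_1$, $B\in\fm_2$, with $\N\fm_1\ll Y^4$ and
$\N\fm_2\ll Y^6$. By Poisson summation, or trivially in the sharp case, it is counted
with error $O(Y^4/\N\fm_1+Y^6/\N\fm_2)$.

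It remains to compute $c_0$ and $\sigma\phi_1(0)$. Write $\phi_\p=w_\p$. At every place
we have
\[
\#(E(K_v)/3E(K_v))=|3|_v^{-1}\,\#E(K_v)[3].
\]
So the Jacobian formula, \S\ref{sparam}(a), \eqref{orbinf}, and \eqref{orbp} show that for
any function $\chi$ of the invariants,
\begin{equation}\label{mass}
\int_{V(K_v)}\phi_v\chi=k_v\int_{K_v^2}\Phi_v\chi .
\end{equation}
Here $k_v$ is $|\mathcal J/3|_v$ times the ratio to $dg_v$ of the measure given by the
invariant form. The Tamagawa number of $\PGL_3$ is $3$~\cite{We}, so
$\prod_vk_v=3|D_K|^4$. Taking $\chi=1$ gives
\[
c_0=|D_K|^{-5}\prod_v\int\phi_v=\frac3{|D_K|}\prod_v\int\Phi_v ,
\]
which is three times the constant in \eqref{curves}.

Next let $\phi_{1,v}(0)$ be the integral of $\phi_v$ over the forms vanishing at $e_1$. The
maximal compact subgroup preserves $\phi_v$ and is transitive on $\P^2(K_v)$. Integrating
over $\{(f,e):f(e)=0\}$ in both orders therefore gives
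\[
\mu_v\,\phi_{1,v}(0)=\int_{V(K_v)}\phi_v(f)\int_{\{f=0\}(K_v)}|\omega_f|_v\ df ,
\]
where $\omega_f$ is the residue of $dx\,dy/f(x,y,1)$. The action of $G$ respects
$\omega_f$, and for a Weierstrass cubic it is the usual differential up to sign. So for
soluble $f$ the inner integral is $\Omega_v(A(f),B(f))$. By \eqref{mass},
$\mu_v\phi_{1,v}(0)=k_v\int\Phi_v\Omega_v$. Since
$\phi_1(0)=|D_K|^{-9/2}\prod_v\phi_{1,v}(0)$, formula \eqref{siegel} yields
$\sigma\phi_1(0)=\alpha$. Subtracting three times \eqref{curves} from the formula of
Theorem~\ref{thcount} now proves Theorem~\ref{thgen}.

To deduce Theorem~\ref{thQ}, we compute the local factors of $\alpha$. Averaged over
$(A,B)\in\O_\p^2$, the integral points of $E_{A,B}$ have measure $1$, as one sees by
solving for $B$. The nonintegral points always have measure $\N\p^{-1}$. Replacing
$(A,B)$ by $(\pi^4A,\pi^6B)$ multiplies $\Omega_\p\,dA\,dB$ by $\N\p^{-9}$. Hence, when
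$\Sigma_\p$ is the set of minimal pairs,
\[
\Bigl(1-\frac1{\N\p}\Bigr)\int_{\Sigma_\p}\Omega_\p=(1-\N\p^{-2})(1-\N\p^{-9}).
\]
Take $K=\Q$ and $X=Y^{12}$, and let $\Phi_\infty$ be the indicator function of
$\{4|A|^3<1,\ 27B^2<1\}$. Then $c_1=\alpha/6$, and Theorem~\ref{thQ} follows because
$6\zeta(2)=\pi^2$.

Finally, let $\fa_1,\ldots,\fa_h$ be integral representatives of the ideal classes of $K$.
Every $E/K$ has a model with $\fa=\fa_i$ for exactly one $i$, and this model is unique up
to $\O^\times$. The condition $\fa=\fa_i$ is given by sets $\Sigma_\p$ of the permitted
kind. The group $\O^\times/\{\pm1\}$ acts properly on
$\prod_{v\mid\infty}(K_v^2\setminus\{0\})$, and cocompactly on each level set of the
archimedean height. Choose a smooth $\chi\geq0$ whose translates under this group sum to
$1$, and whose support is compact wherever the height is bounded above and below. Apply
Theorem~\ref{thgen} with $X=Y^{12}$ and
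\[
\Phi_\infty(A,B)=\chi(A,B)\;\omega\Bigl(\N\fa_i^{-12}\prod_\iota(|\iota A|^6+|\iota B|^4)^{1/2}\Bigr),
\]
and sum over $i$. Each curve is then counted with weight
$2\,\omega(H_K(E)/X)/\#{\rm Aut}_K(E)$, and each $\alpha$ is positive. This proves
Theorem~\ref{thK}.

\end{document}
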